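\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\osc}{osc}

\title{Equidistribution of orbits and singular measures for horocycle flows of three-dimensional Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Ratner's measure classification, equidistribution and orbit closure theorems for products of horocycle flows of mixing volume-preserving Anosov flows on 3-manifolds. This includes all closed oriented surfaces of variable negative curvature. Up to shifts along horocycles, every orbit equidistributes in a product of common finite covers. It follows that a probability measure equidistributes under such a horocycle flow, along a set of times of density $1$, if and only if it gives no mass to any horocycle. These results strengthen the unique ergodicity theorems of Marcus and of Bowen and Marcus, and give a counterpart of Polo's weak twisting theorem for weakly mixing systems with no algebraic structure. Polynomial divergence of orbits is replaced by a doubling estimate for the temporal distance function.
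\end{abstract}

\section{Introduction}

In this paper an {\it Anosov flow} is a $C^\infty$ Anosov flow $g_t$ on a closed connected 3-manifold $X$ which preserves a volume form, is topologically mixing, and has orientable strong unstable bundle. We scale time so that the topological entropy is $1$. The mixing hypothesis excludes only suspensions with constant roof \cite{plante}. Examples are geodesic flows of closed oriented surfaces of negative curvature, their smooth time changes, and suspensions of hyperbolic toral automorphisms with positive eigenvalues under a smooth roof not cohomologous to a constant.

Margulis \cite{margulis} constructed measures on the strong unstable leaves which $g_t$ expands by exactly $e^t$. Moving along the leaves at unit speed for these measures defines a continuous flow $h_s$, the {\it horocycle flow}, with
\[ g_t h_s = h_{e^t s} g_t. \]
It is unique up to replacing $s$ by $cs$ with $c \neq 0$, and any choice will do. Its orbits are called {\it horocycles}. By Marcus \cite{marcus} and Bowen and Marcus \cite{bowenmarcus}, it is minimal and uniquely ergodic. The invariant measure $m$ is the measure of maximal entropy of $g_t$.

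Unique ergodicity says that for every probability measure $\mu$, however singular, the push-forwards $(h_s)_\star \mu$ tend to $m$ on average. Polo \cite{polo} studied when such averaging can be dropped. For minimal nilrotations and Furstenberg's skew products, he proved convergence outside a set of times of uniform density zero whenever $\mu$ projects to Haar measure on the maximal equicontinuous factor. He called this property {\it weak twisting}. As he observed, it cannot hold literally for a non-trivial weakly mixing system, where the hypothesis on $\mu$ no longer excludes point masses. For horocycle flows we determine exactly which measures must be excluded.

\begin{theorem} \label{twistThm}
Let $h_s$ be the horocycle flow of an Anosov flow and let $\mu$ be a probability measure on $X$. If $\mu$ gives zero mass to every horocycle, then there is a set $J \subset [0,\infty)$ of density zero such that
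\[ \lim_{s \to \infty,\ s \notin J} \int_X f \circ h_s \, d\mu = \int_X f \, dm \quad \text{for all } f \in C(X). \]
The same holds with $s$ restricted to the integers. If $\mu$ gives positive mass to some horocycle, then $(h_s)_\star \mu$ does not tend to $m$ along any sequence.
\end{theorem}

This is at bottom a statement about pairs of orbits, and we derive it from a description of all orbits in all products. Let $X_1, \dots, X_d$ carry Anosov flows, not necessarily distinct. We write $g_t$ and $h_s$ also for the diagonal flows on any product of the $X_i$. For $c \in \RR^d$ let $H_c = h_{c_1} \times \cdots \times h_{c_d}$.

Given a set $\alpha$ of indices, a {\it block} is a closed connected set $Y \subset \prod_{i \in \alpha} X_i$, invariant under $g_t$ and $h_s$, whose projection to each factor is a finite covering. Thus a block is a common finite cover of the flows $X_i$, $i \in \alpha$. With the smooth structure lifted from one factor, it is itself an Anosov flow with horocycle flow $h_s$. So it has a unique $h_s$-invariant probability measure $m_Y$. A single $X_i$ is a block.

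\begin{theorem} \label{orbitThm}
For every $x \in X_1 \times \cdots \times X_d$ there are a partition of $\{1, \dots, d\}$, a block $Y_\alpha$ for each part $\alpha$, and $c \in \RR^d$, such that $x \in H_c(\prod_\alpha Y_\alpha)$ and
\[ \lim_{S \to \infty} \frac1S \int_0^S \delta_{h_s x} \, ds = (H_c)_\star \prod_\alpha m_{Y_\alpha}. \]
\end{theorem}

Applying this to arbitrary points, and to generic points of ergodic measures, gives the following.

\begin{corollary}
Every orbit closure of $h_s$ in $X_1 \times \cdots \times X_d$ has the form $H_c(\prod Y_\alpha)$. Every ergodic invariant probability measure has the form $(H_c)_\star \prod m_{Y_\alpha}$.
\end{corollary}

For surfaces, the obstruction to independence is geometric.

\begin{corollary} \label{surfaceCor}
Let $S_1, \dots, S_d$ be closed oriented surfaces with smooth metrics of negative curvature, no two of which have homothetic finite covers. Then the product of their horocycle flows is minimal and uniquely ergodic.
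\end{corollary}

In constant curvature these results follow from Ratner's theorems \cite{ratner83, ratner91}. In variable curvature the closest earlier work is that of Feldman and Ornstein \cite{feldmanornstein}, who showed that measurable isomorphisms between horocycle flows come from conjugacies of the geodesic flows. Joinings of time changes of the constant curvature flow are studied in \cite{ratner86, flaminioforni, klu}. To our knowledge, joinings and orbit closures of products had not been classified in variable curvature, or for other non-algebraic Anosov flows.

Ratner's arguments use the polynomial divergence of nearby orbits. Our substitute is of independent interest, so we state it here. Let $k_r$ be the Margulis flow along strong stable leaves, so that $g_t k_r = k_{e^{-t} r} g_t$. When $|rs|$ is small, the local product structure gives continuous functions $\sigma, \Delta, \rho$ of $(x,r,s)$, equal to $0,0,r$ at $s=0$, with
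\begin{equation} \label{holonomy}
h_{\sigma(s)} k_r x = g_{\Delta(s)} k_{\rho(s)} h_s x.
\end{equation}
The function $\Delta = \Delta_{x,r}$ is the {\it temporal distance}. Write $\osc_I$ for the oscillation of a function on an interval $I$.

\begin{theorem} \label{shearThm}
There are $r_0, C, \kappa, \theta > 0$ such that for all $x$, all $0 < |r| \le r_0$ and all intervals $J \subset I \subset [-1,1]$,
\[ \frac1C \Big( \frac{|J|}{|I|} \Big)^{\kappa} \osc_I \Delta \le \osc_J \Delta \le C \Big( \frac{|J|}{|I|} \Big)^{\theta} \osc_I \Delta,
\qquad \osc_{[-1,1]} \Delta \ge \frac{|r|^\kappa}{C}. \]
\end{theorem}

The proof uses Tsujii's idea of a template function \cite{tsujii, tsujiizhang}, and a dichotomy like that of Foulon and Hasselblatt \cite{foulonhasselblatt}. It is the only place where we need an invariant volume.

\section{Shearing}

In this section we prove Theorem \ref{shearThm} and use it to compare two horocycles which are often close.

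We first recall some consequences of Margulis' construction. The measure $m$ is invariant under $g_t$, $h_s$ and $k_r$. In the local coordinates $(u,a,r) \mapsto h_u g_a k_r x$ it is equivalent to Lebesgue measure. The behavior of the leaf measures under holonomy gives
\[ \partial_s \sigma = e^{\Delta}, \qquad \partial_r \rho = e^{\Delta}. \]
From the definition \eqref{holonomy},
\begin{equation} \label{scaling}
\Delta_{g_t x,\, e^{-t} r}(e^t s) = \Delta_{x,r}(s), \qquad
\Delta_{x,r}(s_0+s) = \Delta_{x,r}(s_0) + \Delta_{h_{s_0}x,\, \rho(s_0)}(s).
\end{equation}
The flow $h_s$ is weakly mixing. Indeed, a nonzero eigenvalue $\lambda$ would give the uncountably many eigenvalues $e^t \lambda$.

Each strong stable or unstable leaf also carries a smooth affine structure. These structures are preserved by $g_t$ and vary continuously with the leaf \cite{katoklewis}. Let $v$ be the affine coordinate on the unstable leaf of $x$ which vanishes at $x$ and has unit derivative there. Let $\omega$ be the analogous coordinate of $k_r x$ on the stable leaf.

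Scale the Riemannian metric so that the arcs $|v| \le 2$ are short. By \eqref{scaling}, Theorem \ref{shearThm} does not depend on the normalization of $h_s$, so in proving it we may assume $h_{[-1,1]} x \subset \{ |v| \le 1 \}$. When convenient we regard $\Delta$ as a function of $v$.

\begin{lemma} \label{templateLem}
There are $\alpha > 0$ and a continuous function $\psi_x(v)$ on $X \times [-1,1]$, vanishing at $v = 0$ and $v=1$, such that for small $\omega$
\[ \Delta(v) = q v + \omega \psi_x(v) + O(|\omega|^{1+\alpha}), \]
uniformly in $x$ and $|v| \le 1$. Here $q = q(x,\omega)$ does not depend on $v$.
\end{lemma}

\begin{proof}
We allow $\alpha$ to decrease from line to line. Fix $t_0$ so that $g_{t_0}$ expands unstable and contracts stable affine coordinates by a factor at least $2$. At each point $g_{-nt_0} x$ choose a transversal containing the local strong stable and unstable manifolds. Give it coordinates $(\xi,v)$ which restrict to the affine coordinates on these two axes, and use flow time as a third coordinate. The charts can be chosen with uniformly bounded derivatives.

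The map $g_{t_0}$ from chart $n$ to chart $n-1$ preserves both axes and is linear on them. So it has the form
\[ (\xi, v, t) \mapsto \big( \ast,\ v(\lambda_n + \xi e_n(\xi,v)),\ t + \xi v \varphi_n(\xi,v) \big) \]
with $\lambda_n \ge 2$ and $e_n, \varphi_n$ smooth. Put $\Lambda_n = (\lambda_1 \cdots \lambda_n)^{-1}$. The point $g_{-nt_0} k_r x$ has coordinates $(\omega_n,0,0)$. Since volume is preserved, $\omega_n \Lambda_n = A_n \omega$, where $A_n$ is independent of $\omega$ and bounded away from $0$ and $\infty$. Let $N$ be the last $n$ for which $|\omega_n|$ is below a small fixed constant. Then $N \asymp \log(1/|\omega|)$.

The strong unstable leaf of $k_r x$ is a graph $(\xi(v), v, T(v))$. If $(\xi_n,v_n,T_n)$ is the $n$-th preimage of this point, then
\begin{equation} \label{sum}
T(v) = T_N + \sum_{n=1}^N \xi_n v_n \varphi_n(\xi_n,v_n).
\end{equation}
The weak stable and unstable bundles are $C^{1+\alpha}$ \cite{hurderkatok}, and $\{\xi=0\}$ is a weak unstable leaf. Hence
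\[ \xi_n/\omega_n = 1 + O(v_n), \qquad \xi_n/\omega_n = b_n(v_n) + O(|\omega_n|^\alpha), \]
where the linearized holonomy $b_n$ is Lipschitz, independent of $\omega$, and has $b_n(0)=1$. It follows that
\[ v_{n-1}/v_n = \lambda_n + \omega_n e_n(\omega_n,0) + O(\omega_n v_n). \]
As $|\omega_n|$ grows geometrically, this first gives $v_n = \Lambda_n v (1+O(\omega_n))$, and so $\omega_n v_n = O(\omega)$. Using the same relation again, we get
\[ v_n = \Lambda_n' v\, (1+O(n\omega)), \]
where $\Lambda_n' = \Lambda_n(1+O(\omega_n))$ does not depend on $v$.

The $n$-th term of \eqref{sum} is therefore
\[ \omega_n \Lambda_n' v \big( \varphi_n(\omega_n,0) + D_n(v) \big) + O(n\omega^2),
\quad D_n = \frac{\xi_n}{\omega_n} \varphi_n(\xi_n,v_n) - \varphi_n(\omega_n,0). \]
Compare $D_n$ with $D_n^0(v) = b_n(\Lambda_n v) \varphi_n(0,\Lambda_n v) - \varphi_n(0,0)$, which is independent of $\omega$. Both are $O(2^{-n})$, and they differ by $O(|\omega_n|^\alpha)$. Since $|\omega_n| \le C^n |\omega|$, the sum of $\min(2^{-n}, |\omega_n|^\alpha)$ over $n$ is bounded by a positive power of $|\omega|$. Also $v_N = O(\omega)$, and $T_N$ is a smooth function of $v_N$ vanishing at $0$. So $T_N$ is linear in $v$ up to $O(N\omega^2)$. Altogether
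\[ T(v) = qv + \omega \sum_{n \ge 1} A_n v D_n^0(v) + O(|\omega|^{1+\alpha}). \]

The strong stable leaf through $(0,v,0)$ meets the weak unstable leaf of $k_r x$ at a point $(\xi',v',t')$ with
\[ \xi' = \omega b_0(v) + O(|\omega|^{1+\alpha}), \qquad v' = v + O(\omega), \qquad t' = p(v) \xi' + O(\omega^2). \]
Here $p(v)$ is the slope $dt/d\xi$ of the strong stable bundle at $(0,v,0)$, and $p(0)=0$. The strong unstable bundle is H\"older, so $T' = O(|\omega|^\alpha)$ and $T(v') = T(v) + O(|\omega|^{1+\alpha})$. Since $\Delta(v) = T(v') - t'$, we have the stated expansion.

Changing $q$, we arrange that $\psi_x(1)=0$. Then $\psi_x(v)$ is the uniform limit of $(\Delta(v) - v\Delta(1))/\omega$ as $\omega \to 0$, so it is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shearThm}]
Write $W = \osc_{[-1,1]} \Delta$, with intervals measured in the parameter $s$. It suffices to find $c, \eta > 0$ such that, for all small $r$,
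\begin{equation} \label{onestep}
\osc_J \Delta \le W/2 \ \text{ if } |J| \le \eta, \qquad
\osc_J \Delta \ge cW \ \text{ if } |J| \ge 1, \qquad W \ge c|\omega|.
\end{equation}
Indeed, by \eqref{scaling} any subinterval can be rescaled to $[-1,1]$ with a stable parameter of size at most $2|r|$. So the first two estimates can be iterated, which gives the power laws. Moreover $|\omega| \ge c|r|^\kappa$, as one sees by flowing backward for time $\log(1/|r|)$.

Call an unstable arc {\it flat} if on that arc $\Delta/\omega$ tends to zero modulo affine functions of $v$ as $\omega \to 0$. By \eqref{scaling}, this does not depend on the base point and is preserved by $g_t$. There are two cases.

Suppose no arc is flat, so that no $\psi_x$ is affine on an interval. By compactness,
\[ \osc_J (q'v + \psi_x) \asymp 1+|q'| \]
uniformly in $x$, in $q' \in \RR$, and in $J$ with $|J| \ge 1$. By equicontinuity, the same oscillation divided by $1+|q'|$ tends uniformly to zero with $|J|$. Now \eqref{onestep} follows from Lemma \ref{templateLem}.

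Suppose some arc is flat. Its forward images become dense, because $h_s$ is minimal. By continuity, $\psi_x = 0$ for all $x$. Take $|\omega|$ equal to a small fixed constant, and apply Lemma \ref{templateLem} at the point $g_t x$ where the unstable coordinate has been multiplied by $2^j$. The stable coordinate there is $O(2^{-j})$, so
\[ \Delta(v) = q_j v + O(2^{-j(1+\alpha)}) \quad \text{for } |v| \le 2^{-j}. \]
Thus $q_{j+1} - q_j = O(2^{-j\alpha})$, and $\Delta(v) = O(v)$.

Consider small rectangles in transversals, bounded by weak stable and weak unstable leaves. Their area, for the flow-invariant area form, is comparable to the product of their sides, since the weak foliations are $C^1$. Every such rectangle can be flowed to one whose stable side has the fixed length above. So its temporal distance is at most a constant times its area.

Temporal distance is an additive, flow-invariant function of oriented rectangles. It is therefore the integral of a bounded invariant density, which is constant because volume is ergodic. If the constant were zero, the strong foliations would be jointly integrable and the flow would be a suspension with constant roof \cite{plante}. So it is nonzero, and $\osc_J \Delta$ is comparable to $|\omega|$ times the Riemannian length of $h_J x$. This again gives \eqref{onestep}.
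\end{proof}

Define the boxes
\[ B(U,A,R)x = \{ h_u g_a k_r x : |u| \le U,\ |a| \le A,\ |r| \le R \}, \qquad B_\e = B(\e,\e,\e). \]
The sets $B_\e x$ form a uniform neighborhood basis, and $g_t B(U,A,R)x = B(e^tU, A, e^{-t}R) g_t x$. Fix a small $a_0 \in (0,1/10)$. After replacing $k_r$ by $k_{cr}$ with $c$ small, we may assume the following.
\begin{enumerate}
\item The coordinates $(u,a,r)$ of a point of $B(U,a_0,R)x$ are unique if $UR \le 10$.
\item For $|rs| \le 1$, the functions in \eqref{holonomy} are defined, $|\Delta| \le a_0/2$ and $|\rho| \le 2|r|$.
\item Theorem \ref{shearThm} holds with $r_0=1$.
\end{enumerate}
We use common constants for the finitely many flows in any argument. If $y' = h_u g_a k_r y$ and $|rs| \le 1$, then \eqref{holonomy} at $(y,r)$ gives, for every $s'$,
\begin{equation} \label{relative}
h_{s'} y' = h_{u + s' - e^a \sigma(s)}\, g_{a+\Delta(s)}\, k_{\rho(s)}\, h_s y.
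\end{equation}
The next lemma says that the lag in this formula behaves like a polynomial.

\begin{lemma} \label{goodLem}
Let $|r| \le 1$, $|a| \le a_0$, and $f(s) = b_0 + b_1 s - e^a \sigma(s)$ on $[-1,1]$, with $b_0,b_1 \in \RR$. Put $\|f\| = \sup |f| + \sup |f'|$. After decreasing $\theta$ if necessary,
\begin{enumerate}
\item $|r|^\kappa \le C\|f\|$;
\item $\|f\| \le C |I|^{-\kappa-1} \sup_I |f|$ for every subinterval $I$;
\item $|\{ s : |f(s)| \le \gamma \}| \le C (\gamma/\|f\|)^\theta$ for every $\gamma>0$, if $f \neq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $f' = b_1 - e^{a+\Delta}$, so $f'$ and $\Delta$ have comparable oscillation on every interval. This gives (1).

By the upper bound in Theorem \ref{shearThm}, $|f'| \ge \frac12 \sup_I |f'|$ on some subinterval of $I$ of length $c|I|$. Hence
\begin{equation} \label{markov}
\sup_I |f'| \le C |I|^{-1} \sup_I |f|.
\end{equation}
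By the lower bound, $\osc_{[-1,1]} f' \le C|I|^{-\kappa} \sup_I |f'|$. Together these prove (2).

By \eqref{markov} and (2), every $I$ contains an interval of length $c|I|$ on which $|f| \ge c|I|^{\kappa+1} \|f\|$. So there is a fixed integer $b$ such that, as long as $c|I|^{\kappa+1}\|f\| > \gamma$, one of the $b$ equal parts of $I$ misses $\{|f| \le \gamma\}$. Repeated subdivision proves (3).
\end{proof}

The following is a version of Ratner's basic lemma \cite{ratner86}.

\begin{lemma} \label{shadowLem}
For each $\beta>0$ there are $\e, C_\beta>0$ with the following property. Let $t \ge 0$ and $0 \le \delta \le \e$, and let $\tau \in C^1[0,1]$ satisfy
\[ \tau(0)=0, \qquad |\tau'-1| \le \delta, \qquad |\tau'(s) - \tau'(s')| \le \delta |s-s'|^\theta. \]
If the set $E = \{ s \in [0,1] : g_t h_{\tau(s)} y' \in B_\e\, g_t h_s y \}$ has measure at least $\beta$, then $y' = h_u g_a k_r y$ with
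\[ |u| + |a| + |r|^\kappa \le C_\beta (e^{-t} + \delta). \]
\end{lemma}

\begin{proof}
Let $\e \le a_0/2$. For $s \in E$ we have
\[ h_{\tau(s)} y' = h_{u_s} g_{a_s} k_{r_s} h_s y, \qquad |u_s| \le \e e^{-t}, \quad |a_s| \le \e, \quad |r_s| \le \e e^t. \]
Let $E_0$ be the part of $E$ where $|r_s| \le 1$. For $j \ge 1$, let $E_j$ be the part where $2^{j-1} < |r_s| \le 2^j$. If $E_j$ is nonempty, then $2^j \le e^t$.

Let $I$ be a dyadic interval of length $2^{-j}$ containing a point $s_0 \in E_j$. Write $u,a,r$ for the coordinates at $s_0$, and take $\sigma,\Delta,\rho$ at $(h_{s_0}y, r)$. For $s \in I$ and $w = s-s_0$, formula \eqref{relative} gives
\begin{equation} \label{lag}
h_{\tau(s)} y' = h_{\ell(s)} g_{a+\Delta(w)} k_{\rho(w)} h_s y, \qquad \ell(s) = u + \tau(s) - \tau(s_0) - e^a \sigma(w).
\end{equation}
These coordinates lie in the box $B(5 \cdot 2^{-j}, a_0, 2^{j+1})$. So do $(u_s,a_s,r_s)$ for $s \in E_j$. By uniqueness, $|\ell| \le \e e^{-t}$ on $E_j \cap I$.

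Suppose $j \ge 1$. Replacing $\tau$ by its tangent line at $s_0$ changes $\ell$ by at most $\delta 2^{-j(1+\theta)}$. Now rescale by $g_{j \log 2}$. We obtain a function $f$ as in Lemma \ref{goodLem}, whose stable parameter has size between $1/2$ and $1$. Thus $\|f\| \ge c$, while $|f| \le \e(2^j e^{-t} + 2^{-j\theta})$ on the rescaled copy of $E_j \cap I$. Applying Lemma \ref{goodLem} (3) and summing over $I$ and $j$ gives
\[ \sum_{j \ge 1} |E_j| \le C \e^\theta \sum_{2 \le 2^j \le e^t} (2^j e^{-t} + 2^{-j\theta})^\theta \le C \e^\theta. \]
Choose $\e$ to make this less than $\beta/2$. Then $|E_0| \ge \beta/2$.

Now take $j=0$ and $I=[0,1]$. The function $f(w) = u + w - e^a \sigma(w)$ differs from $\ell$ by at most $\delta$, so $|f| \le e^{-t}+\delta$ on a set of measure $\beta/2$. Lemma \ref{goodLem} (3) gives $\|f\| \le C_\beta(e^{-t}+\delta)$. This bounds $\ell(0)$. It bounds $a+\Delta$, because $f' = 1 - e^{a+\Delta}$, and it bounds $|r|^\kappa$ by part (1). Put $s=0$ in \eqref{lag}.
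\end{proof}

\begin{corollary} \label{avoidCor}
For all $D \ge 1$ and $\beta>0$ there is $\e>0$ such that, if $y$ and $y'$ lie on different horocycles, the set
\[ \{ s \ge 0 : h_s y' \in B(D,\e,\e) h_s y \} \]
has upper density at most $\beta$.
\end{corollary}

\begin{proof}
Let $\e_1$ be given by Lemma \ref{shadowLem} and put $\e = \e_1^2/D$. Applying $g_{-\log(D/\e_1)}$ to both points, we may replace the box by $B_{\e_1}$. If the upper density exceeds $\beta$, then for arbitrarily large $t$ the lemma applies to $g_{-t}y$ and $g_{-t}y'$, with $\tau(s)=s$ and $\delta=0$. Flowing forward again, we get $y' = h_u g_a k_r y$ with $|u| \le C_\beta$ and with $a,r \to 0$ as $t \to \infty$. So $y'$ is on the horocycle of $y$.
\end{proof}

\section{Joinings}

The aim of this section is to classify the invariant measures on a product of two factors, and to show that pairwise independence implies independence. The first steps follow Ratner \cite{ratner83}. We call a block in $X_1 \times X_2$ a {\it correspondence}.

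\begin{theorem} \label{joinThm}
An ergodic $h_s$-invariant probability measure on $X_1 \times X_2$ is either $m_1 \times m_2$ or $(\id \times h_c)_\star m_Y$, for some correspondence $Y$ and some $c \in \RR$. There are at most countably many correspondences.
\end{theorem}

In the next two lemmas, $Z$ is a finite product of Anosov flows, $\nu$ is the product of their measures $m$, and $X$ is one more Anosov flow. A {\it joining} is an ergodic $h_s$-invariant probability measure $\mu$ on $Z \times X$ which projects to $\nu$. Its other marginal is necessarily $m$. We write $\mu_z$ for the conditional measures on $X$.

If $\mu$ is invariant under $\id \times h_c$ for some $c \ne 0$, then $\mu = \nu \times m$. Indeed, the $\mu_z$ are then $h_c$-invariant, their average is $m$, and $m$ is ergodic for $h_c$.

\begin{lemma} \label{finiteLem}
If a joining $\mu$ is not $\nu \times m$, then there is $n$ such that almost every $\mu_z$ is uniform on a set $\Phi(z)$ of $n$ points.
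\end{lemma}

\begin{proof}
By the remark above, there is a continuous function $F$ such that both $F_\pm = F \circ (\id \times h_{\pm 1})$ have $\mu$-integral different from that of $F$. Let $K$ be a set of generic points, of positive measure, on which the ergodic averages of $F$ and $F_\pm$ converge uniformly. We claim that for small $\e$ there are no distinct $(z,y), (z,y') \in K$ with $y' = h_u g_a k_r y \in B_\e y$.

If $a=r=0$, then $\mu$ is invariant under $\id \times h_u$, which is impossible. Otherwise, consider the lag $L(s) = u + s - e^a \sigma(s)$ in \eqref{relative} with $s'=s$. Suppose $S|r| \le 1$ and $|L| \le 1$ on $[0,S]$. Lemma \ref{goodLem}, applied to $L(Sw)/S$, shows that on $[0,S]$
\begin{equation} \label{slow}
|L'| + |a+\Delta| + (S|r|)^\kappa \le C/S.
\end{equation}
If $r \ne 0$ and $\e$ is small, this fails for $S = 1/|r|$. If $r=0$, then $L$ is affine and non-constant. In both cases there is a first $S>0$ with $|L(S)|=1$, and $S|r| \le 1$. Also $S \to \infty$ as $\e \to 0$.

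Fix a small $\eta>0$. By \eqref{slow}, for $s \in [(1-\eta)S,S]$ the point $h_s y'$ is close to $h_{L(S)} h_s y$. The distance tends to zero with $\eta$ and $\e$. So, over this time interval, the average of $F$ along the orbit of $(z,y')$ is close to the average of $F_+$ or $F_-$ along the orbit of $(z,y)$. For $\eta$ fixed small enough and $\e \to 0$, this contradicts the choice of $F$ and $K$.

The claim shows that $K$ has finite fibers over $Z$. So $\mu_z(\{y\})>0$ on a set of positive $\mu$-measure. This function of $(z,y)$ is invariant, hence constant.
\end{proof}

We call $n$ the {\it degree} of $\mu$ and $\Phi(z)$ its {\it fibers}.

\begin{lemma} \label{isolateLem}
For each $n$ there is $\e>0$ with the following property. Let $\mu,\mu'$ be joinings of degree $n$, with fibers $\Phi,\Phi'$. If $\Phi'(z)$ meets $B_\e \Phi(z)$ for $z$ in a set of measure at least $1/2$, then $\mu' = (\id \times h_c)_\star \mu$ for some $c$.
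\end{lemma}

\begin{proof}
Take $\e$ from Corollary \ref{avoidCor} with $D=1$ and $\beta = 1/(4n^2)$. The invariant measure $\int \delta_z \times \mu_z \times \mu'_z \, d\nu$ gives mass at least $2\beta$ to $\{(z,y,y') : y' \in B_\e y\}$. By the ergodic theorem, a set of triples of positive measure visits this set with frequency greater than $\beta$. For such triples, $y' = h_c y$ for some $c$. Choose one for which $(z,y)$ is $\mu$-generic and $(z,y')$ is $\mu'$-generic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{joinThm}]
Let $\mu$ be ergodic and different from $m_1 \times m_2$. Let $n$ be its degree over $X_1$, and let $\Phi$ be its fibers.

{\it Invariance under $g_t$.} The measure $(g_a)_\star \mu$ is a joining with fibers $g_a \Phi(g_{-a}x)$. These converge to $\Phi(x)$ in measure as $a \to 0$. By Lemma \ref{isolateLem}, for each small $a$ the measure $\mu$ is invariant under some map $(\id \times h_c) \circ g_a$.

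Maps of this form make up a copy of the $ax+b$ group, with translations $\id \times h_c$. The stabilizer of $\mu$ contains an element over every $a$, and no non-trivial translation. It is therefore abelian. After replacing $\mu$ by some $(\id \times h_c)_\star \mu$, we may assume that it contains $g_1$. The centralizer of $g_1$ is $\{g_a\}$, so $\mu$ is now invariant under every $g_a$.

By \cite[Proposition B.5]{zimmer}, we may take $\Phi$ to be exactly equivariant under $g_t$ and $h_s$ on an invariant set $X'$ of full measure.

{\it Continuity of the fibers.} Take $\e$ from Lemma \ref{shadowLem} for $X_2$, with $\beta = 1/(2n)$. Choose a compact $K \subset X'$ with $m_1(K) > 19/20$ on which $\Phi$ is continuous. There is $\delta_0>0$ such that, whenever $x,x' \in K$ are $\delta_0$-close, $\Phi(x')$ meets $B_\e y$ for each $y \in \Phi(x)$.

The function
\[ x \mapsto \int_0^2 1_{K^c}(g_t h_s x) \, ds = e^{-t} \int_0^{2e^t} 1_{K^c}(h_s g_t x) \, ds \]
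tends to $2m_1(K^c)$ in $L^1(m_1)$, by the mean ergodic theorem and the invariance of $m_1$ under $g_t$. So there are $t_i \to \infty$ such that, for almost every $x$, this integral is less than $1/8$ for all large $i$.

Fix a small $r$. For almost every $x$, both $x$ and $x' = k_r x$ lie in $X'$ and have the last property. Take $\sigma, \Delta, \rho$ at $(x,r)$. For all $t \ge 0$ and $s \in [0,1]$, the points
\[ g_t h_s x \quad \text{and} \quad g_t h_{\sigma(s)} x' = g_{\Delta(s)} k_{e^{-t}\rho(s)} g_t h_s x \]
are $\delta_0$-close. Since $1/2 \le \sigma' \le 2$, for large $i$ and $t=t_i$ both points lie in $K$ for $s$ in a set of measure at least $1/2$.

Let $y \in \Phi(x)$. For each such $s$, equivariance gives $y' \in \Phi(x')$ with
\[ g_t h_{\sigma(s)} y' \in B_\e\, g_t h_s y. \]
A single $y'$ works on a set of measure at least $\beta$, for infinitely many $t_i$. By Theorem \ref{shearThm} for $X_1$, the function $\tau = \sigma$ satisfies the hypotheses of Lemma \ref{shadowLem} with $\delta = C \osc_{[-1,1]} \Delta$. This $\delta$ tends to zero with $r$, uniformly in $x$. Letting $t_i \to \infty$ in the lemma, we find that the distance from $y$ to $y'$ is bounded by a quantity which depends only on $r$ and tends to zero with $r$.

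Apply this also with $-r$ in place of $r$. It follows that the Hausdorff distance between $\Phi(x)$ and $\Phi(k_r x)$ has such a bound, for each small $r$ and almost every $x$. Now use Fubini's theorem and the identity $\Phi(h_u g_a k_r x) = h_u g_a \Phi(k_r x)$. For almost every $x$, the essential diameter of $\Phi(B_\eta x)$ tends to zero with $\eta$, uniformly in $x$. So $\Phi$ agrees almost everywhere with a continuous map from $X_1$ to the space of subsets of $X_2$ with at most $n$ points.

This continuous map is equivariant. The set where it has fewer than $n$ points is closed, $h_s$-invariant and proper, hence empty. So the support $Y$ of $\mu$ is an $n$-sheeted covering of $X_1$. By symmetry it is also a finite covering of $X_2$. It is connected because $\mu$ is ergodic. Thus $Y$ is a correspondence and $\mu = m_Y$.

{\it Countability.} Suppose $Y$ and $Y'$ are correspondences of degree $n$ whose fibers are uniformly close. Lemma \ref{isolateLem} gives $m_{Y'} = (\id \times h_c)_\star m_Y$. Both measures are $g_t$-invariant, so $m_Y$ is invariant under $\id \times h_{c(e^t-1)}$. Hence $c=0$ and $Y=Y'$. The correspondences of degree $n$ therefore form a discrete subset of a separable metric space.
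\end{proof}

The next argument is in the spirit of Ryzhikov and Thouvenot \cite{ryzhikovthouvenot}.

\begin{lemma} \label{pidLem}
If an $h_s$-invariant probability measure $\mu$ on $X_1 \times \cdots \times X_d$ projects to $m_i \times m_j$ for all $i \ne j$, then $\mu = m_1 \times \cdots \times m_d$.
\end{lemma}

\begin{proof}
The measures $m_i \times m_j$ are ergodic, so we may assume $\mu$ is ergodic. Let $d \ge 3$. By induction, the projection to any $d-1$ factors is the product measure. If $\mu$ is not the product, then it has finite degree over $Z = X_1 \times \cdots \times X_{d-1}$.

Let $\mu'$ be the image of $\mu$ under $h_a$ acting on $X_1$ alone. For small $a \ne 0$, Lemma \ref{isolateLem} applies. It shows that $\mu$ is invariant under a map
\[ h_a \times \id \times \cdots \times \id \times h_c. \]
If $c=0$, ergodicity of $h_a$ makes the first coordinate independent of the others. If $c \ne 0$, ergodicity of $h_a \times h_c$ on $m_1 \times m_d$ makes the pair of first and last coordinates independent of the others. In either case $\mu$ is the product, a contradiction.
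\end{proof}

\section{Orbits and singular measures}

We now derive the results of the introduction from the case of two points. Call $(x,y) \in X_1 \times X_2$ {\it related} if it lies in $(\id \times h_c)Y$ for some correspondence $Y$ and some $c$.

\begin{theorem} \label{pairThm}
The orbit of every unrelated pair equidistributes for $m_1 \times m_2$.
\end{theorem}

\begin{proof}
Let $\lambda$ be a limit of the empirical measures of an unrelated pair $(x,y)$. By Theorem \ref{joinThm} and the ergodic decomposition, it suffices to show that $\lambda$ gives zero mass to each of the countably many compact sets
\[ \mathcal N = \bigcup_{|c| \le D} (\id \times h_c)Y, \]
where $Y$ is a correspondence and $D$ is a positive integer.

Let $Y$ have degree $n$ and fibers $\Phi$. Given $\beta>0$, take $\e<1$ from Corollary \ref{avoidCor} for $D+1$ and $\beta$. Since $\Phi$ is continuous, the set
\[ V = \{ (x',y') : y' \in B(D+1,\e,\e) \Phi(x') \} \]
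is a neighborhood of $\mathcal N$. If $(h_s x, h_s y) \in V$, then $h_s y \in B(D+1,\e,\e) h_s y_0$ for one of the $n$ points $y_0 \in \Phi(x)$. None of these points is on the horocycle of $y$. So the visits to $V$ have upper density at most $n\beta$, and $\lambda(\mathcal N) \le n\beta$. Let $\beta \to 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orbitThm}]
Among all ways of placing $x$ in a set $H_c(\prod Y_\alpha)$, choose one with the fewest blocks. There is at least one way, since each $X_i$ is a block. As $H_c$ commutes with $h_s$, we may assume $c=0$.

Regard each $Y_\alpha$ as an Anosov flow, and write $x = (x_\alpha)$. A correspondence between two distinct parts $Y_\alpha$ and $Y_{\alpha'}$ is a block for $\alpha \cup \alpha'$. So if $(x_\alpha, x_{\alpha'})$ were related, we could merge these two parts after shifting the coordinates in $\alpha'$. Hence all these pairs are unrelated.

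By Theorem \ref{pairThm}, any limit of the empirical measures of $x$ projects to the product measure on each $Y_\alpha \times Y_{\alpha'}$. By Lemma \ref{pidLem} it is $\prod m_{Y_\alpha}$. If there is only one block, this is just unique ergodicity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{surfaceCor}]
Scale the metrics to have entropy $1$. By Theorem \ref{orbitThm}, it suffices to show that a common finite cover $Y$ of two geodesic flows, on $T^1S_1$ and $T^1S_2$, yields isometric finite covers of the surfaces.

The image $\Gamma_i$ of $\pi_1(Y)$ in $\pi_1(S_i)$ has finite index, so its center is trivial. The kernel of $\pi_1(Y) \to \Gamma_i$ is central, so it is exactly the center of $\pi_1(Y)$. This identifies $\Gamma_1$ with $\Gamma_2$. Let $S_i'$ be the cover of $S_i$ with group $\Gamma_i$. Then $Y$ covers $T^1S_i'$.

Every closed geodesic of $S_1'$ has an iterate which lifts to a periodic orbit in $Y$. That orbit projects to a closed geodesic of $S_2'$ with the same length, in the corresponding free homotopy class. So $S_1'$ and $S_2'$ have the same marked length spectrum. They are isometric by the theorem of Otal \cite{otal} and Croke \cite{croke}.
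\end{proof}

The passage from pairs of orbits to singular measures is a second moment argument, used for circle averages in \cite{chaikahubert}.

\begin{proof}[Proof of Theorem \ref{twistThm}]
The related pairs form a $\sigma$-compact subset of $X \times X$. By Theorem \ref{joinThm}, the points related to a given $x$ lie on countably many horocycles. So if $\mu$ gives zero mass to every horocycle, then $\mu \times \mu$-almost every pair is unrelated.

Let $f \in C(X)$ be real with $\int f \, dm = 0$. Then
\[ \frac1S \int_0^S \Big( \int f \circ h_s \, d\mu \Big)^2 ds
= \iint \frac1S \int_0^S f(h_s x) f(h_s y) \, ds \, d\mu(x) \, d\mu(y). \]
This tends to zero by Theorem \ref{pairThm} and dominated convergence. The usual diagonal argument over a countable dense set of functions $f$ produces $J$. The function $s \mapsto \int f \circ h_s \, d\mu$ is uniformly continuous, so the integers at which its absolute value exceeds a given positive number also have density zero. This gives the statement for integer times.

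Conversely, suppose $\mu$ gives positive mass to an arc $h_{[-D,D]}x$. Then every limit of $(h_s)_\star \mu$ gives at least that mass to some arc $h_{[-D,D]}x'$. Such an arc is $m$-null.
\end{proof}

\begin{example}
The set $J$ in Theorem \ref{twistThm} cannot be removed. In contrast with nilrotations, it cannot even be taken to have uniform density zero.

Let $\gamma$ be a short segment of a $g_t$-orbit. The identity $h_s g_a x = g_a h_{e^{-a}s} x$ and the minimality of $h_s$ show that, for every subsegment $\gamma'$ and every nonempty open set $U$, the curve $h_s \gamma'$ meets $U$ for all large $s$. Choose nonempty open sets $U_j$ so that $h_s U_j$ has diameter less than $1/j$ for $0 \le s \le j$. Construct a Cantor set in $\gamma$ inductively, choosing $s_j \to \infty$ so that $h_{s_j}$ maps all $2^j$ segments of stage $j$ into $U_j$.

Let $\mu$ be a non-atomic probability measure on this Cantor set. Each horocycle meets $\gamma$ in a countable set, so the theorem applies to $\mu$. Yet $(h_s)_\star \mu$ is supported in a set of diameter less than $1/j$ throughout $[s_j, s_j+j]$.
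\end{example}

\begin{question}
Does Theorem \ref{shearThm}, and with it Theorem \ref{orbitThm}, hold for mixing Anosov flows on 3-manifolds which preserve no volume?
\end{question}

\end{document}
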